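\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathcal D}
\newcommand{\RR}{\mathcal R}
\newcommand{\kk}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\dx}{\partial_x}
\newcommand{\les}{\lesssim}
\newcommand{\df}{\overrightarrow{d}}
\newcommand{\db}{\overleftarrow{d}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Invariance of white noise for KP-II]{Invariance of white noise for the KP-II equation on the plane}
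\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Kadomtsev--Petviashvili II equation on $\R^2$ with two-dimensional white noise as initial data. We construct a global flow which preserves white noise and solves the equation in a weak form of its Lax representation. The flow is the limit in probability of an integrable time discretization, viewed in a frame of diverging speed. It is the only such flow that commutes with the Darboux transformations. The proof uses the eternal solutions of the stochastic heat equation and superpositions of them over the spectral parameter.
\end{abstract}

\maketitle

\section{Introduction}

We consider the real-valued Kadomtsev--Petviashvili II equation (KP-II):
\begin{equation}\label{kp}
\dx(u_t+u_{xxx}-6uu_x)+3u_{yy}=0,\qquad (x,y)\in\R^2 .
\end{equation}
It is Hamiltonian and completely integrable. The quadratic part $\frac12\iint u_x^2-3(\dx^{-1}u_y)^2$ of its Hamiltonian is indefinite, so there is no Gaussian measure on which to build a Gibbs measure. The conserved mass, on the other hand, points to the white noise
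\[
\text{``}d\mu=Z^{-1}\exp\big(-\tfrac14\textstyle\iint u^2\big)du\text{''},
\]
that is, the centered Gaussian measure with $\E\langle u,\vp\rangle^2=2\|\vp\|_{L^2}^2$. Every other variance reduces to this one by scaling. The question we address is whether KP-II has a flow that preserves $\mu$.

The study of invariant measures for dispersive equations goes back to Lebowitz--Rose--Speer \cite{LRS} and Bourgain \cite{Bo94}. In one dimension, invariance of white noise is known for KdV on the circle \cite{QV,Oh} and on the line \cite{KMV}, and for the fourth-order cubic Schr\"odinger equation \cite{OTW}. White noise data for the cubic Schr\"odinger equation on the circle were treated very recently in \cite{NLS}. In two dimensions, there are stationary weak solutions of the Euler equations with white noise vorticity, obtained by compactness \cite{Fl}.

For KP-II, Bourgain \cite{Bo93} proved global well-posedness in $L^2$. Hadac--Herr--Koch \cite{HHK} reached the scaling-critical space $\dot H^{-\frac12,0}(\R^2)$, and Herr--Schippa--Tzvetkov \cite{HST} went below $L^2$ on the torus. See also \cite{MST} for perturbations of line solitons and \cite{Chen} for large data scattering. All these results need data that are locally square integrable in $y$. White noise does not decay and lies in $H^{s,0}_{\rm loc}$ for no $s$. Its regularity in the parabolic scaling of \eqref{kp} is just below $-\frac32$, a full derivative under the critical index. To our knowledge, no dynamics of any kind had been constructed for it.

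Our starting point is the work of Chapouto and Forlano \cite{CF} on KdV and mKdV. Building on \cite{KVZ}, they take a conserved quantity that is defined non-perturbatively for every value of the spectral parameter, and integrate it over that parameter with weights chosen to produce cancellations. They then prove invariance of the resulting measures by the method of commuting flows \cite{KV}. We use such superpositions twice: to choose the approximating dynamics, and to control them at long wavelengths.

The spectral problem for \eqref{kp} is
\begin{equation}\label{she}
\psi_y=\psi_{xx}-u\psi .
\end{equation}
When $u$ is white noise, this is the stochastic heat equation, with $y$ in the role of time. For each $p\in\R$ it has a positive solution $e^{H_p}$ on the whole plane, with $H_p(x,y)\sim px$ as $|x|\to\infty$; see Proposition \ref{P:eternal}. We define the Darboux transformation
\begin{equation}\label{darboux}
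\D_pu=u-2\dx^2H_p[u].
\end{equation}
For decaying potentials, the analogue of the quantity in \cite{CF} is $A(p)=\iint(\dx H_p-p)^2$. At the linearized level, $\D_\kk\D_{-\kk}^{-1}$ is the time-one map of the Hamiltonian $-2\int_{|p|>\kk}A(p)\,dp$, and its symbol is
\[
\exp\big(-2i\xi\kk^{-1}+\tfrac{i}{6}\kk^{-3}(\xi^3-3\eta^2/\xi)+O(\kk^{-5})\big).
\]
Up to a translation, it thus advances KP-II by the time $\eps_\kk:=1/(6\kk^3)$. This is Miwa's discretization \cite{Miwa}. Let $\tau_{x,y}u=u(\cdot+x,\cdot+y)$ and let $\digamma$ be the digamma function. Our approximating maps are
\begin{equation}\label{T}
T_\kk=\tau_{2\digamma'(\kk),0}\,\D_\kk\,\D_{-\kk}^{-1}.
\end{equation}
Since $2\digamma'(\kk)=2\kk^{-1}+\kk^{-2}+O(\kk^{-3})$, the translation exceeds the classical one by a drift of speed about $6\kk$. This is the only renormalization.

The square of white noise is undefined, so we have to say what a solution is. As in \cite{KMV,HGKV}, we impose the equation on objects built from the Lax operator. For $p_1<p_2<p_3$, set
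\begin{equation}\label{XY}
\begin{gathered}
X=H_{p_2}-H_{p_1},\qquad Y=H_{p_3}-H_{p_2},\qquad a=X_x,\qquad b=Y_x,\\
w=ab(a+b)+a^2\dx(b/a).
\end{gathered}
\end{equation}
For smooth functions, the Lax representation of KP-II is equivalent to the identities
\begin{equation}\label{lax}
X_xY_t-X_tY_x=-4\big(w_x+w\,\dx(H_{p_1}+H_{p_2}+H_{p_3})\big);
\end{equation}
see Lemma \ref{L:smooth}. For white noise, $a$, $b$ and $w$ turn out to be positive continuous functions of $x$, and the last product is a Stratonovich integral in $x$. We may therefore test the right-hand side against $\vp(X,y)$, for $\vp\in C_c^\infty(\R^2)$:
\begin{equation}\label{L}
L_\vp=4\iint w\,\dx[\vp(X,y)]\,dx\,dy-4\iint\vp(X,y)\,w\circ d_x(H_{p_1}+H_{p_2}+H_{p_3})\,dy .
\end{equation}

\begin{definition}\label{D:flow}
A \emph{KP-II flow on white noise} is a group $(\Phi_t)_{t\in\R}$ of $\mu$-preserving maps, continuous in probability and commuting with translations, with the following properties.

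(a) For $p\ne p'$, the additive constant in $(H_p-H_{p'})[\Phi_tu]$ can be chosen, measurably in $(t,u)$, so that this field differs from $(H_p-H_{p'})[u]$ by an integrable stationary field of mean $-4(p^3-p'^3)t$.

(b) With these constants, for all $p_1<p_2<p_3$, $\vp\in C_c^\infty(\R^2)$ and $t\in\R$, almost surely
\begin{equation}\label{weak}
\Big[\iint\vp(X,y)\,Y X_x\,dx\,dy\Big]_0^t=\int_0^tL_\vp(t')\,dt' .
\end{equation}
\end{definition}

Identity \eqref{weak} is the weak form of \eqref{lax}, and it contains no infinite constant. It does not see a uniform drift in $x$. Condition (a) fixes that drift by matching the free solutions $e^{px+p^2y-4p^3t}$.

\begin{theorem}[Invariance of white noise for KP-II]\label{T:main}\

\textup{(i)} Each $T_\kk$ preserves $\mu$. For every $t\in\R$, the limit
\[
\Phi_tu=\lim_{\kk\to\infty}T_\kk^{\lfloor 6\kk^3t\rfloor}u
\]
exists in $L^m(d\mu;H^s_{\rm loc}(\R^2))$ for all $m<\infty$ and $s<-1$, locally uniformly in $t$.

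\textup{(ii)} $(\Phi_t)$ is a KP-II flow on white noise. In particular, $\int f(\Phi_tu)\,d\mu=\int f(u)\,d\mu$ for all $t\in\R$ and $f\in L^1(d\mu)$.

\textup{(iii)} $(\Phi_t)$ commutes with every $\D_p$, and it is the only KP-II flow on white noise that does.
\end{theorem}

Poincar\'e's theorem, applied to $\Phi_1$, gives recurrence.

\begin{corollary}
For $\mu$-almost every $u$, there are $t_n\to\infty$ such that $\Phi_{t_n}u\to u$ in $H^s_{\rm loc}(\R^2)$ for all $s<-1$.
\end{corollary}

\begin{remark}
The solution is a measurable function of its initial datum, and no subsequence is extracted. On the other hand, we solve the equation only in the sense of Definition \ref{D:flow}. We do not prove that classical solutions with mollified data converge to $\Phi_tu$. We prove continuity in $t$ in $L^m(d\mu)$, but not pathwise.
\end{remark}

\begin{remark}
The algebra of Darboux transformations is classical \cite{MS}. Pompili \cite{Pom} studies the KP-II Miura map through eternal solutions of the forced Burgers equation. Proposition \ref{P:darboux} below is a continuum form of the Burke property of O'Connell--Yor \cite{OY}. Its algebraic part appears for smooth potentials in \cite{OW}, and the joint law of the $H_p(\cdot,0)$ that it yields is the KPZ horizon of \cite{GRSS}. The link between KP and KPZ found in \cite{QR}, where distribution functions solve KP, is a different one.
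\end{remark}

We now describe the proof. The maps $T_\kk$ commute, so their iterates converge once one step is understood with an error $o(\kk^{-3})$. The obstacle is that $\D_\kk$ transports all the differences $H_p-H_{p'}$ by a common displacement, which is very singular at that order. We remove it by viewing $Y$ as a function of $X$. One step then changes this function by an explicit integral, which can be expanded by stochastic calculus in $x$ (Proposition \ref{P:step}).

This gives convergence only up to a random, slowly varying translation. To rule that out, we recover the coordinate $x$ as a superposition $\sum_p\nu_pH_p$, with $\sum\nu_p=0$ and $\sum p\nu_p=1$. Each $H_p$ fluctuates like a Brownian motion, but over long distances these fluctuations are almost uncorrelated in $p$. Their cancellation gives the required decay (Proposition \ref{P:IR}).

Section \ref{S:prelim} collects notation and the results that we quote. Section \ref{S:construct} constructs the maps $\D_p$ and proves estimates at fixed $y$. Section \ref{S:inv} proves Theorem \ref{T:main}.

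\section{Preliminaries}\label{S:prelim}

\subsection{Notations}
We write $\E$ for expectation under $\mu$ and $\|\cdot\|_m$ for the norm of $L^m(d\mu)$. When the variable $y$ is omitted, it equals $0$. We fix an even $\rho\in C_c^\infty(-1,1)$ with $\rho\ge0$ and $\int\rho=1$, and set $\rho_\Lambda=\Lambda^{-1}\rho(\cdot/\Lambda)$. We also set $\RR u(x,y)=u(-x,-y)$. Recall that $\digamma'(k)=\sum_{n\ge0}(n+k)^{-2}\le k^{-2}+k^{-1}$.

A field $F$ is \emph{stationary} if $F[u](x,y)=F[\tau_{x,y}u](0,0)$. Translations are mixing for $\mu$, so a stationary field that does not depend on $x$ is deterministic. We use versions of our maps and fields for which covariance under $\tau_{x,0}$ holds for all $x$ at once.

An \emph{automorphism} is an invertible $\mu$-preserving map, modulo null sets. We use three standard facts about them. If $S_j\to S$ in probability, then $F\circ S_j\to F\circ S$ in $L^m$ for every $F\in L^m$, $m<\infty$. If $F\circ S_j\to F$ in probability for a family of $F$ that generates the $\sigma$-algebra, then $S_j\to\Id$. If the $S_j$ commute and $S_jS_l^{-1}\to\Id$ as $j,l\to\infty$, then $S_j$ converges to an automorphism.

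We write $\int w\,\df h$ and $\int w\,\db h$ for the limits in probability of left-point and right-point Riemann sums in $x$, and $\int w\circ dh$ for their average. If $I(x)$ is such an integral from $0$ to $x$ and $g\in C_c^1$ is random, then $\int g\,dI$ means $-\int g'I\,dx$.

\subsection{Structures for KP-II}

\begin{lemma}\label{L:smooth}
Let $u$ be smooth in $(t,x,y)$. Let $\psi_p=e^{H_p}$, $p\in\R$, be smooth solutions of \eqref{she} with $a,b,w>0$ for every triple. Then \eqref{lax} holds for every triple if and only if there are functions $c,e$ such that
\begin{equation}\label{lax2}
\partial_t\psi_p=-4\dx^3\psi_p+(6u+c)\dx\psi_p+(3u_x+e)\psi_p\qquad\text{for all }p.
\end{equation}
In that case $c=c(t,y)$, and $u+c/6$ solves \eqref{kp}.
\end{lemma}

The usual Lax pair is the case $c=0$. For fields that are stationary in $(t,x,y)$ and ergodic in $x$, $c$ is a constant, which amounts to a uniform drift.

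\begin{proof}
Let $\Psi=(\psi_{p_1},\psi_{p_2},\psi_{p_3})$ and $\Pi=\psi_{p_1}\psi_{p_2}\psi_{p_3}$. Then
\[
\det(\Psi,\Psi_x,\Psi_{xx})=\Pi w,\qquad \det(\Psi,\Psi_x,\Psi_t)=\Pi\,(X_xY_t-X_tY_x).
\]
So \eqref{lax} says that $\det(\Psi,\Psi_x,\Psi_t+4\Psi_{xxx})=0$. No Wronskian of two of the $\psi_p$ vanishes, so this holds for all triples exactly when \eqref{lax2} does.

Cross-differentiating \eqref{she} and \eqref{lax2} shows that every $\psi_p$ is annihilated by
\[
2c_x\dx^2+(c_{xx}+2e_x-6u_y-c_y)\dx-\big(u_t+u_{xxx}-(6u+c)u_x+e_y+3u_{xy}-e_{xx}\big).
\]
Since $w\neq0$, all three coefficients vanish. Hence $c_x=0$, $e_x=3u_y+c_y/2$ and $u_t+u_{xxx}-(6u+c)u_x+e_y=0$. Differentiating the last identity in $x$ finishes the proof.
\end{proof}

\subsection{The stochastic heat equation}
From now on $u$ has law $\mu$, and \eqref{she} is read in the It\^o sense. Let $\mathcal F_{y_0}$ be generated by $u|_{\{y<y_0\}}$. Equation \eqref{she} has a positive continuous Green's function, whose ratio to the heat kernel has locally bounded moments of all real orders \cite{AJRS}. An adapted weak solution whose second moments are $O(e^{C|x|})$ is the mild solution, and is given by integrating its initial datum against the Green's function. A positive continuous function on $\R^2$ that is propagated by the Green's function is an \emph{eternal solution}.

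We quote two results, rescaled to our normalization. The first is due to Janjigian, Rassoul-Agha and Sepp\"al\"ainen; the Brownian marginals go back to \cite{BG}.

\begin{proposition}[\cite{JRS,AJRS}]\label{P:eternal}
For each $p\in\R$, there is a continuous field $H_p=H_p[u]$, a measurable function of $u$ with $H_p(0,0)=0$, such that:

\textup{(i)} $e^{H_p}$ is an eternal solution. The increments of $H_p$ are stationary, and those within $\{y\le y_0\}$ are $\mathcal F_{y_0}$-measurable.

\textup{(ii)} For each $y$, $h_p(x,y):=H_p(x,y)-H_p(0,y)-px$ is a standard two-sided Brownian motion in $x$. For $m\in\R$ and bounded $y$, $\E e^{mH_p(x,y)}\le Ce^{C|x|}$.

\textup{(iii)} Let $f>0$ be continuous, with $x^{-1}\log f(x)\to p$ as $|x|\to\infty$. The solution with datum $f$ at $y=y_0$, divided by its value at the origin, converges to $e^{H_p}$ locally uniformly as $y_0\to-\infty$, almost surely.
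\end{proposition}

Conditioning on the datum in (iii) gives the following uniqueness statement.
\begin{itemize}
\item[(U)] Let $\psi$ be an eternal solution with $x^{-1}\log\psi(x,y)\to p$. Suppose that $\psi(\cdot,y_0)/\psi(0,y_0)$ is independent of $u|_{\{y>y_0\}}$ for all $y_0$, with a law that does not depend on $y_0$. Then $\psi$ is a constant multiple of $e^{H_p}$.
\end{itemize}
Shears and reflections preserve $\mu$, and so (U) gives
\begin{equation}\label{sym}
\begin{gathered}
H_p[u(x+2py,y)]=px+p^2y+H_0[u](x+2py,y),\\
H_p[u(-x,y)]=H_{-p}[u](-x,y).
\end{gathered}
\end{equation}

The second result is the existence, reversibility and uniqueness of stationary energy solutions of the stochastic Burgers equation.

\begin{proposition}[\cite{GoJ,GuJ,GP}]\label{P:burgers}
The field $V=\dx H_0$ satisfies
\begin{equation}\label{burgers}
V_y=V_{xx}+\lim_{\eps\to0}\dx(\rho_\eps*_xV)^2-u_x,
\end{equation}
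with the limit taken in probability after testing in $(x,y)$. The reversed field $\RR V$ satisfies the same equation with another white noise $u'$ of law $\mu$. For every $y_0$, $\RR V(\cdot,y_0)$ is independent of $u'|_{\{y>y_0\}}$, and for $y\ge y_0$ the field $\RR V$ is the logarithmic $x$-derivative of a solution of \eqref{she} with noise $u'$.
\end{proposition}

Since $\dx C_c^\infty$ is dense in $L^2(\R^2)$, a white noise is a measurable function of its $x$-derivative. In particular, \eqref{burgers} shows that $V$ determines $u$.

\section{Construction of the approximating maps}\label{S:construct}

\subsection{Darboux transformations of white noise}

\begin{lemma}\label{L:rev}
For each $q$, the map $\D_q$ is an automorphism that commutes with translations, and
\begin{equation}\label{rev}
H_q[\RR\D_qu]=-\RR H_q[u].
\end{equation}
Thus $e^{-H_q}$ solves the backward stochastic heat equation with noise $\D_qu$. The increments of $H_q$ within $\{y\ge y_0\}$ are functions of $\D_qu|_{\{y>y_0\}}$.
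\end{lemma}

\begin{proof}
By \eqref{sym}, we may take $q=0$. Reflecting \eqref{burgers} shows that $\RR V$ solves \eqref{burgers} with $\RR\D_0u$ in place of $u$. Hence $\dx u'=\dx\RR\D_0u$. The field $\RR u'-\D_0u$ is then stationary, independent of $x$ and centered, so it vanishes. Therefore $\D_0$ preserves $\mu$.

By Proposition \ref{P:burgers} and (U), the two sides of \eqref{rev} have the same $x$-derivative. Their difference is invariant under $x$-translations of $u$, and so it is deterministic. Both sides have mean $\E H_0(x,y)$, so they agree. Finally, \eqref{rev} gives $\D_q\RR\D_q=\RR$, and $\D_q$ is invertible.
\end{proof}

\begin{proposition}\label{P:darboux}
Let $p\ne q$. Then $H_p-H_q$ is $C^1$ in $x$, the field $R_{p,q}:=\dx(H_p-H_q)$ has the sign of $p-q$, and
\begin{equation}\label{lift}
H_p[\D_qu]=H_p[u]+\log|R_{p,q}|+\text{\rm const}.
\end{equation}
If $k=p-q>0$, then
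\begin{equation}\label{Rint}
\frac1{R_{p,q}(x)}=\int_0^\infty e^{Z(x-s)-Z(x)}ds,\qquad Z(x)=kx+h_p[\D_qu](x)-h_q[u](x),
\end{equation}
and the two Brownian motions in $Z$ are independent. Moreover, $\D_p\D_q=\D_q\D_p$.
\end{proposition}

\begin{proof}
By reflection, we may assume $p>q$. Let $\phi=e^{H_p[\D_qu]}$ and $\phi^*=e^{-H_q[u]}$. These are a forward and a backward solution for the noise $\D_qu$. We work on a strip $y_0\le y\le y_1$ and normalize $\phi(0,y_0)=\phi^*(0,y_1)=1$. By Lemma \ref{L:rev}, $\phi(\cdot,y)$ and $\phi^*(\cdot,y)$ are independent for each $y$.

\emph{Step 1: a conservation law.} Let $\phi_\eps$ and $\phi^*_\eps$ be the solutions with the same data at $y_0$ and $y_1$, respectively, and with the noise mollified in $x$ by $\rho_\eps$. They converge to $\phi$ and $\phi^*$ in $L^m(d\mu)$, locally uniformly \cite{BC}, and their moments are $O(e^{C|x|})$ uniformly in $\eps$. In Stratonovich form the two equations are adjoint to each other, because the It\^o corrections agree. Hence
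\begin{equation}\label{cons}
(\partial_y+\dx^2)(\phi_\eps\phi_\eps^*)=2\dx(\phi^*_\eps\dx\phi_\eps).
\end{equation}
For $g$ supported in a fixed interval, the weighted energy estimate for the heat equation gives
\[
\int_0^{y_1-y_0}\!\!\int|\dx e^{s\dx^2}g|^2e^{C|x|}dx\,ds\les\|g\|_{L^2}^2.
\]
By the mild formulation and the Burkholder inequality, it follows that
\begin{equation}\label{wiener}
\Big\|\int g\,\dx\phi_\eps(x,y)\,dx\Big\|_m\les_m (y-y_0)^{-\frac12}\|g\|_{L^2},
\end{equation}
uniformly in $\eps$, and also with $\phi$ in place of $\phi_\eps$. This defines $\int g\,\dx\phi$ for random $g\in L^2$ independent of $\phi(\cdot,y)$. Conditioning on the backward solutions and approximating them by smooth functions, we pass to the limit in \eqref{cons}, tested in $x$ and integrated in $y$.

\emph{Step 2: its potential.} Let $\Omega(x,y)=\int_{-\infty}^x\phi\phi^*dx'$, which is finite since $p>q$. For $g\in C_c^\infty(\R)$, Step 1 shows that
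\[
\Big[\int g\,\Omega\,dx\Big]_{y_0}^y-\int_{y_0}^y\!\int\big(g'\phi\phi^*+2g\,\phi^*\dx\phi\big)dx\,dy'
\]
is unchanged when $g$ is replaced by $g(\cdot+n)$. After this replacement, it equals $(\phi\phi^*)(-n,y_0)$ times a variable whose law does not depend on $n$. The first factor tends to zero, so the expression vanishes. That is,
\begin{equation}\label{pot}
\Omega_x=\phi\phi^*,\qquad \Omega_y+\Omega_{xx}=2\phi^*\dx\phi .
\end{equation}

\emph{Step 3: It\^o's formula.} We now renormalize so that $\phi^*(0,y_0)=1$. This multiplies $\phi^*$ and $\Omega$ by a constant with finite moments. Then $\psi:=1/\phi^*$ is an adapted solution of \eqref{she} with noise $u$. The field $\Omega$ is also $(\mathcal F_y)$-adapted, because $\D_qu$ is. By \eqref{wiener} and \eqref{pot}, the field $\Omega_1=\Omega-\int\rho\,\Omega(\cdot,y_0)\,dx$ has moments $O(e^{C|x|})$.

Test the equation for $\psi$ against $g\,(\rho_\eps*_x\Omega_1)$, which is adapted, smooth in $x$ and absolutely continuous in $y$. By \eqref{pot}, the drift of $\int g\psi\,(\rho_\eps*\Omega_1)dx$ is
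\[
\int g''\psi\,(\rho_\eps*\Omega_1)+2\int g'\psi\,\rho_\eps*(\phi\phi^*)+2\int\big(\rho_\eps*(g\psi)\big)\phi^*\,\dx\phi .
\]
The coefficient of $\dx\phi$ is independent of $\phi(\cdot,y)$ and tends to $g$. By \eqref{wiener}, the last two terms tend to $2\int g'\phi+2\int g\,\dx\phi=0$. So $\Omega_1\psi$ is a weak solution of \eqref{she}, and hence a mild one.

It follows that $\Omega\psi$ is an eternal solution. It satisfies the hypotheses of (U) with slope $p$, so $e^{H_p-H_q}$ is a constant multiple of $\Omega$. Thus $R_{p,q}=\phi\phi^*/\Omega$, which gives \eqref{lift} and \eqref{Rint}. Finally, \eqref{lift} gives
\[
\D_p\D_qu=u-2\dx^2\big(H_p+H_q+\log|R_{p,q}|\big),
\]
which is symmetric in $p$ and $q$.
\end{proof}

By \eqref{lift}, any ratio $R_{p,q}/R_{p',q}$ is $C^1$ in $x$. So $w$ in \eqref{XY} is well defined, and
\begin{equation}\label{wprod}
w=a(a+b)\big(b+\dx\log\tfrac{a+b}a\big)=R_{p_2,p_1}[u]\;R_{p_3,p_1}[u]\;R_{p_3,p_2}[\D_{p_1}u].
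\end{equation}

\subsection{Estimates at fixed $y$}

\begin{lemma}\label{L:gap}
Let $k=p-q>0$ and $R=R_{p,q}$.

\textup{(i)} $R(x)$ has the Gamma distribution with shape $k$ and scale $1$. In particular, $\E\log R=\digamma(k)$.

\textup{(ii)} For all $x$, $0\le\E[h_p(x)h_q(x)]\le\digamma'(k)$.

\textup{(iii)} For fixed $x$, $\int_0^x\big(k^{-1}(R-k)^2-1\big)dx'\to0$ in $L^2(d\mu)$ as $k\to\infty$.

\textup{(iv)} Let $q_-\le p_1<p_2<p_3\le q_+$. Then $\int w\,\df h_{q_-}$ and $\int w\,\db h_{q_+}$ are a forward and a backward It\^o integral against Brownian motion. In particular, they obey the It\^o isometry.
\end{lemma}

\begin{proof}
Part (i) is Dufresne's identity \cite{Duf}, applied to \eqref{Rint}.

For (ii), we may take $x>0$. By \eqref{lift}, $h_p(x)=h_p[\D_qu](x)+\log R(0)-\log R(x)$. The first two terms are independent of $h_q(x)$. Let $\pi(s)=R(x)e^{Z(x-s)-Z(x)}$, a probability density on $(0,\infty)$. Gaussian integration by parts gives
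\[
\E[h_p(x)h_q(x)]=\E\int\min(s,x)\,\pi(s)\,ds\le\E\int s\,\pi(s)\,ds=\partial_k\E\log R=\digamma'(k).
\]

For (iii), let $\beta=Z-kx$, a Brownian motion of variance $2$. By \eqref{Rint} and It\^o's formula,
\[
d\log R=d\beta+(k-R)dx,\qquad d(R-k\log R)=(R-k)d\beta+\big(R-(R-k)^2\big)dx .
\]
By (i), $\|R-k\|_2=k^{1/2}$ and $\Var(R-k\log R)\les1$ for large $k$. We integrate the second identity and divide by $k$.

For (iv), let $\mathcal G_x$ be generated by $\D_{q_-}u|_{\{y<0\}}$ and the increments of $h_{q_-}$ on $(-\infty,x]$. By Lemma \ref{L:rev}, $h_{q_-}$ is a Brownian motion in this filtration. By \eqref{Rint}, each $R_{p,q_-}$ with $p>q_-$ is adapted. Hence so are $a$, $b$ and $w$. The claim for $q_+$ follows by reflection.
\end{proof}

The differences of the $H_p$ are $C^1$, so (iv) defines the Stratonovich integral in \eqref{L}. Explicitly,
\begin{equation}\label{strat}
\begin{gathered}
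2w\circ dH_{p_2}=w\,\df h_{p_1}+w\,\db h_{p_3}+w(p_1+a+p_3-b)\,dx,\\
w\circ d(H_{p_1}+H_{p_2}+H_{p_3})=3w\circ dH_{p_2}+w(b-a)\,dx .
\end{gathered}
\end{equation}

For $\kk>\max|p_i|$, set $R_\pm=|R_{\pm\kk,p_2}|$ and
\[
J_\pm(\theta)=(R_\pm\pm\theta a)(R_\pm\mp\theta b),\qquad 0\le\theta\le1 .
\]
Each factor of $J_+$ is at least $R_{\kk,p_3}$, and each factor of $J_-$ is at least $R_{p_1,-\kk}$. We define $E_\pm$ by
\begin{equation}\label{E}
\kk^3\int_0^1\frac{\theta\,d\theta}{J_\pm(\theta)}=\frac\kk2-(R_\pm-\kk)+E_\pm .
\end{equation}
Elementary algebra gives
\begin{equation}\label{E2}
E_\pm=\frac{(R_\pm-\kk)^2(2R_\pm+\kk)}{2R_\pm^2}+\kk^3\int_0^1\frac{\pm\theta^2(b-a)R_\pm+\theta^3ab}{R_\pm^2J_\pm(\theta)}\,d\theta .
\end{equation}

\begin{lemma}\label{L:mix}
Fix $p_1$ and $p_2\ge p_1+8$. Let $\kk$ be large, and let $\max(p_2+8,1)\le p_3\le\kk/2$. Then
\begin{equation}\label{mix}
|\E F|\les K\qquad\text{and}\qquad\Var\int_0^xF\,dx'\les K^2|x|
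\end{equation}
hold with $K=p_3^3$ for $F=wE_\pm$ and for $F=w(p_1+a+p_3-b)$. They hold with $K=\kk^{-1}$ for $F=\log(1\pm a/R_\pm)$. The constants depend only on $p_1$ and $p_2$.
\end{lemma}

\begin{proof}
For the upper signs, let $(s_1,s_2,s_3,s_4)=(p_1,p_2,p_3,\kk)$. For the lower signs, we reflect in $x$ and take $(-p_3,-p_2,-p_1,\kk)$. The reflection exchanges $a$ and $b$, preserves $w$, and turns $R_-$ into $R_+$. The argument below covers both cases.

Let $u_1=u$, $u_{i+1}=\D_{s_i}u_i$ and $B_i=h_{s_i}[u_i]$. By Lemma \ref{L:rev}, $B_1,\dots,B_4$ are independent Brownian motions. For $i<j$, let $R_{ij}=R_{s_j,s_i}[u_i]$, $k_{ij}=s_j-s_i$ and $k_j=s_j-s_{j-1}\ge8$. By \eqref{lift}, $R_{ij}$ is given by \eqref{Rint} with
\begin{equation}\label{Zij}
Z=k_{ij}x+B_j-B_i-\sum_{i<l<j}\log R_{lj}+\text{const}.
\end{equation}
So $R_{ij}(0)$ is a function of the increments of $B_1,\dots,B_4$ on $(-\infty,0]$.

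For any such function $F$, let $F^{(d)}$ be its value after the increments on $(-\infty,-d]$ are resampled. Write $F=O^*(K)$ if for every $m$ there is $c>0$ such that, for all large $\kk$ and all $d\geq0$,
\[
\|F\|_m\les_mK,\qquad\|F-F^{(d)}\|_m\les_mKe^{-cd}.
\]
By interpolation, it suffices to check the second bound for $m=1$. These bounds add and multiply. Also, $F^{(d)}(0)$ is independent of $F(-d)$. So the covariance of $F(0)$ and $F(-d)$ is $O(K^2e^{-cd})$, and \eqref{mix} follows from $F=O^*(K)$.

We claim that $\log(R_{ij}/k_{ij})=O^*(k_j^{-1/2})$. The moment bound follows from Lemma \ref{L:gap}(i). For the second bound we use induction on $j-i$. Let $f(s)=Z(-s)-Z(0)$ and $\pi(s)=R_{ij}(0)e^{f(s)}$. Since $Z$ is a Brownian motion of variance $2$ and drift $k_{ij}\ge8$, H\"older's inequality gives $\|\pi(s)\|_2\les k_{ij}e^{-k_{ij}s/2}$. By Jensen's inequality,
\[
\|\log R_{ij}-\log R_{ij}^{(d)}\|_1\le2\int_0^\infty\|f(s)-f^{(d)}(s)\|_2\,\|\pi(s)\|_2\,ds .
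\]
The first factor in the integral is always $O(s^{1/2})$. For $s\le d$, it is $O(k_j^{-1/2}e^{-c(d-s)})$ by \eqref{Zij} and the induction hypothesis. Taking $c\le1$ and integrating proves the claim.

Consequently, $R_{ij}=O^*(k_{ij})$ and $R_{14}=k_{14}+O^*(\kk^{1/2})$. With \eqref{wprod}, we obtain
\[
a,b=O^*(p_3),\qquad w=O^*(p_3^2),\qquad R_+=R_{14}-R_{12}=\kk+O^*(\kk^{1/2}+p_3).
\]
Both $R_+$ and the factors of $J_+$ are bounded below by a Gamma variable of shape at least $\kk/2$. Their reciprocals are therefore $O^*(\kk^{-1})$. Now \eqref{E2} gives $E_\pm=O^*(p_3)$, which proves the assertions with $K=p_3^3$. For the last one, fix $p_3$ and write $\log(1\pm a/R_\pm)=\pm\int_0^1a(R_\pm\pm\theta a)^{-1}d\theta$.
\end{proof}

\section{Invariance}\label{S:inv}

\subsection{A Lagrangian frame}
Let $S$ be an automorphism that commutes with translations. A \emph{lift} of $S$ is a family of integrable stationary fields $\Delta_p^S$ with the following property. Setting $H_p^S=H_p+\Delta_p^S$, each difference $H^S_p-H^S_{p'}$ equals $(H_p-H_{p'})[Su]$ up to a random constant. Only the differences $\Delta^S_p-\Delta^S_{p'}$ matter, and by ergodicity they are determined by their means.

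Lifts compose by the rule $\Delta^{SS'}=\Delta^{S'}+\Delta^S\circ S'$. Means add under composition, so lifts of commuting maps commute. We lift $\tau_{x,y}$ by $H_p^S=\tau_{x,y}H_p$. We lift $\D_q$ by $\Delta_p=\log|R_{p,q}|$; only values $p\ne q$ will occur. By Lemma \ref{L:gap}(i),
\begin{equation}\label{mean}
\E\Delta_p^{T_\kk}=\digamma(\kk-p)-\digamma(\kk+p)+2p\digamma'(\kk)=-4p^3\eps_\kk+O_p(\kk^{-4}).
\end{equation}

Fix $p_1<p_2<p_3$, let $k_0=p_2-p_1$, and define $X^S,Y^S$ from the $H_p^S$ as in \eqref{XY}. For each $y$, $X^S(\cdot,y)$ is an increasing bijection of $\R$. We define $\sigma(S)$, $\gamma(S)$ and $\widehat S$ by
\[
X^S(\sigma(S),0)=0,\qquad\gamma(S)=Y^S(\sigma(S),0),\qquad\widehat Su=\tau_{\sigma(S),0}Su,
\]
and we set $U_SF=F\circ\widehat S$. Only $\gamma$ depends on $p_3$, and we write $\gamma_{p_3}$ when needed. Translations in $x$ have $\gamma=0$ and $U=\Id$.

Let $\vt_c$ be the lift of the identity with $X^{\vt_c}=X-c$ and $Y^{\vt_c}=Y$. Then $\widehat\vt_c$ is a time change of the flow $\tau_{x,0}$. It is therefore ergodic and preserves the probability measure
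\[
d\Q=k_0^{-1}a(0,0)\,d\mu .
\]
The same tilt appears for viscous shocks in \cite{DR}. From now on, $\|\cdot\|$ is the norm of $L^1(d\Q)$. Stationarity and the substitution $c=-X(-x)$ give, for $F\ge0$,
\begin{equation}\label{campbell}
\E_\Q\int F(\tau_{x,0}u,X(x))\,dx=k_0^{-1}\,\E\int F(u,c)\,dc .
\end{equation}

\begin{lemma}\label{L:cocycle}
Let $S$ and $S'$ be lifted automorphisms.

\textup{(i)} We have $\widehat{SS'}=\widehat S\widehat{S'}$. For $\zeta\in\{\sigma,\gamma\}$, we have $\zeta(SS')=\zeta(S')+U_{S'}\zeta(S)$.

\textup{(ii)} $U_S$ is an isometry of $L^1(d\Q)$.

\textup{(iii)} We have $\|\sigma(S)\|=k_0^{-1}\|X^S-X\|_1$ and $\E_\Q\sigma(S)=-k_0^{-1}\E[X^S-X]$. Moreover, $\|\gamma(S)\|\les\|X^S-X\|_2+\|Y^S-Y\|_2$.
\end{lemma}

\begin{proof}
After translation by $\sigma(S')$, the pair $(X^{S'},Y^{S'}-\gamma(S'))$ becomes $(X,Y)[\widehat{S'}u]$. Since $\Delta^S$ is stationary, the pair $(X^{SS'},Y^{SS'}-\gamma(S'))$ becomes $(X^S,Y^S)[\widehat{S'}u]$. This proves (i).

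Let $F$ be bounded. The map $\widehat S$ commutes with $\widehat\vt_c$, so the Ces\`aro mean in $c$ of $F(\widehat\vt_c\widehat Su)$ is $\E_\Q U_SF$. On the other hand, $\widehat Su$ lies on the $\widehat\vt$-orbit of $Su$, and the law of $Su$ is equivalent to $\Q$. So the same mean is $\E_\Q F$. This proves (ii).

The interval between $0$ and $\sigma(S)$ is the set where $X$ and $X^S$ have opposite signs. Applying \eqref{campbell} to its positive and negative parts gives the two identities in (iii). Inserting the weight $b$ gives $\|Y(\sigma(S))\|=k_0^{-1}\E[b|X^S-X|]$. Finally, $\gamma(S)-Y(\sigma(S))=U_SF$ with $F=(Y^S-Y)(0,0)\circ S^{-1}$. Its norm is $\|F\|\les\|Y^S-Y\|_2$.
\end{proof}

All lifted maps below belong to one commutative group. For such maps, (i) and (ii) give
\begin{equation}\label{swap}
(U_{S'}-1)\zeta(S)=(U_S-1)\zeta(S'),\qquad\|\zeta(SS'^{-1})\|=\|\zeta(S)-\zeta(S')\| .
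\end{equation}
Let $\mathcal V\subset L^1(d\Q)$ be the closed span of the integrable variables $\gamma(S')$. It is invariant under the operators $U_S$ with $\gamma(S)\in L^1(d\Q)$. By \eqref{swap},
\begin{equation}\label{equi}
\|\gamma(S_j)\|\to0\quad\Longrightarrow\quad U_{S_j}F\to F\ \text{ for all }F\in\mathcal V .
\end{equation}

We use the averaging operators
\[
M_\vp=\iint\vp(c,y)\,U_{\vt_c\tau_{0,y}}\,dc\,dy,\qquad N_\Lambda=\int\rho_\Lambda(c)\,U_{\vt_c}\,dc,
\]
which commute with every $U_S$. Write $Y^S=G^S(X^S,y)$ and $Y=G(X,y)$. By Lemma \ref{L:cocycle}(i), $U_{\vt_c\tau_{0,y}}\gamma(S)=G^S(c,y)-G(c,y)$. Hence
\begin{equation}\label{Mgamma}
M_\vp\gamma(S)=\iint\vp(X^S,y)\,Y^SX^S_x\,dx\,dy-\iint\vp(X,y)\,YX_x\,dx\,dy .
\end{equation}
If $\vp\ge0$ has integral one, then \eqref{swap} gives
\begin{equation}\label{approx}
\sup_S\|(1-M_\vp)\gamma(S)\|\le2\sup_{(c,y)\in\operatorname{supp}\vp}\|\gamma(\vt_c\tau_{0,y})\| .
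\end{equation}
By Lemma \ref{L:cocycle}(iii), this tends to zero as the support of $\vp$ shrinks to the origin.

The next lemma transfers estimates in $x$ to the new frame.

\begin{lemma}\label{L:transfer}
Let $\Lambda\ge1$. Let $\chi$ be supported in $[-2\Lambda,2\Lambda]$, with $|\chi|\les\Lambda^{-1}$. If a process $I$ satisfies $\|I(x)\|_2\le K(1+|x|/\Lambda)$ for all $x$, then
\[
\Big\|\int\chi(X)\,I\,a\,dx\Big\|\les_{k_0}K .
\]
\end{lemma}

\begin{proof}
By H\"older's inequality, the left-hand side is at most a constant times
\[
\Lambda^{-1}\|a\|_8^2\int\|I(x)\|_2\;\mu\big(|X(x)|\le2\Lambda\big)^{\frac14}dx .
\]
The variable $X(x)-k_0x$ is a difference of two Gaussians of variance $|x|$. So the probability is $O(e^{-c|x|})$ for $|x|\ge4\Lambda/k_0$.
\end{proof}

\subsection{Expansion of one step}

\begin{proposition}\label{P:step}\

\textup{(i)} For all $p_1<p_2<p_3$ and $\vp\in C_c^\infty(\R^2)$, we have $L_\vp\in\mathcal V$ and
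\[
\lim_{\kk\to\infty}\|\eps_\kk^{-1}M_\vp\gamma(T_\kk)-L_\vp\|=0 .
\]

\textup{(ii)} Under the hypotheses of Lemma \ref{L:mix}, for all $\Lambda\ge1$,
\begin{align*}
\|(N_\Lambda-N_{2\Lambda})\gamma_{p_3}(T_\kk)\|&\les\eps_\kk\,p_3^3\,\Lambda^{-\frac12},\\
\|(N_\Lambda-N_{2\Lambda})\sigma(T_\kk)\|&\les\eps_\kk\,\kk^2\Lambda^{-\frac12}.
\end{align*}
\end{proposition}

\begin{proof}
\emph{Step 1: an exact formula.} We work at $y=0$, with $\chi\in C_c^\infty(\R)$. The functions $r=\pm a/R_\pm$ and $g=b/a$ are $C^1$. For $0\le\theta\le1$, set
\[
X^\theta=X-\log(1+\theta r),\qquad Y^\theta=Y+\log(1-\theta rg).
\]
This interpolates between $(X,Y)$ and its image under $\D_{\pm\kk}$. A direct computation, in which $r_x$ cancels, gives
\[
\dx X^\theta\partial_\theta Y^\theta-\partial_\theta X^\theta\dx Y^\theta=-\frac{\theta r^2\,(g(a+b)+g_x)}{(1+\theta r)(1-\theta rg)}=-\frac{\theta w}{J_\pm(\theta)} .
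\]
Differentiating $\int\chi(X^\theta)Y^\theta\dx X^\theta dx$ in $\theta$ and integrating by parts, we obtain
\[
\int\chi(c)\,U_{\vt_c}\gamma(\D_{\pm\kk})\,dc=-\int w\int_0^1\frac{\theta\,\chi(X^\theta)}{J_\pm(\theta)}\,d\theta\,dx .
\]
Let $\Upsilon_\kk=\kk^3(\gamma(\D_\kk)-\gamma(\D_{-\kk}))=\kk^3U_{\D_{-\kk}}\gamma(T_\kk)$. When we insert \eqref{E}, the terms $\kk/2$ cancel, and
\begin{equation}\label{exact}
\int\chi(c)\,U_{\vt_c}\Upsilon_\kk\,dc=\int\chi(X)\,w\,(R_+-R_--E_++E_-)\,dx-Q_++Q_-,
\end{equation}
where
\[
Q_\pm=\kk^3\int w\int_0^1\frac{\theta\,[\chi(X^\theta)-\chi(X)]}{J_\pm(\theta)}\,d\theta\,dx .
\]
Moreover, $(R_+-\kk)dx=dh_\kk-dH_{p_2}$ and $(R_--\kk)dx=dH_{p_2}-dh_{-\kk}$. Taking right-point sums in the first identity and left-point sums in the second, we get
\begin{equation}\label{RR}
w(R_+-R_-)\,dx=w\,\db h_\kk+w\,\df h_{-\kk}-2w\circ dH_{p_2}.
\end{equation}

\emph{Step 2: proof of} (i). By Lemma \ref{L:gap}(i), $R_\pm=\kk+O(\kk^{1/2})$ in every $L^m$. Hence \eqref{E2} gives
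\[
E_\pm=\tfrac32\kk^{-1}(R_\pm-\kk)^2\pm\tfrac13(b-a)+o(1)\quad\text{in }L^m(d\mu).
\]
By \eqref{campbell}, the $o(1)$ term contributes $o(1)$ to \eqref{exact} in $L^1(d\Q)$. By \eqref{campbell} and Taylor's formula, $Q_\pm\to\mp\frac13\int\chi'(X)aw\,dx$ in $L^1(d\Q)$.

For the oscillating terms we use the following observation. Let $Z_\kk(z)$ be random fields with $\|Z_\kk(z)\|_2\les1+|z|$, whose integrals over each box tend to zero in $L^1(d\mu)$. Then
\begin{equation}\label{osc}
\int fZ_\kk\,dz\to0\ \text{ in }L^1(d\mu)\qquad\text{whenever }\int(1+|z|)\|f(z)\|_2\,dz<\infty .
\end{equation}
Indeed, $f$ can be approximated by finite sums of bounded random variables times indicators of boxes.

Lemma \ref{L:gap}(iii) and \eqref{osc}, with $f=a(0)\chi(X)w$, let us replace $\kk^{-1}(R_\pm-\kk)^2$ by $1$ in \eqref{exact}. These two terms then cancel.

The first two terms of \eqref{RR} become small only after averaging in $y$. Fix $x$ and $x'$. By \eqref{sym}, the field $y\mapsto h_{\pm\kk}(x',y)-h_{\pm\kk}(x,y)$ has the law of
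\[
y\mapsto\big(h_0(x')-h_0(x)\big)\circ\tau_{\pm2\kk y,\,y}.
\]
By mixing, its covariance at distinct values of $y$ tends to zero. So its integrals over intervals tend to zero in $L^2$.

Now let $I_\kk(x,y)=\int_0^x(w\,\db h_\kk+w\,\df h_{-\kk})$, computed at height $y$. By Lemma \ref{L:gap}(iv), $\|I_\kk(x,y)\|_2\les|x|^{1/2}$, and the Riemann sums converge to $I_\kk(x,y)$ in $L^2$ uniformly in $\kk$ and $y$. Applying \eqref{osc} to each term of a Riemann sum, we see that the integrals of $I_\kk$ over boxes tend to zero. A second use of \eqref{osc}, with $f=a(0,0)\dx[\vp(X,y)]$, gives
\[
\iint\vp(X,y)\,d_xI_\kk\,dy\to0\quad\text{in }L^1(d\Q).
\]
In both cases the integrability of $f$ follows as in Lemma \ref{L:transfer}.

We now take $\chi=\vp(\cdot,y)$ in \eqref{exact}, apply the isometry $U_{\tau_{0,y}}$, and integrate in $y$. The result is
\[
M_\vp\Upsilon_\kk\to\iint\Big(-2\vp(X,y)\,w\circ dH_{p_2}-\tfrac23\vp(X,y)\,w(b-a)\,dx+\tfrac23w\,\dx[\vp(X,y)]\,dx\Big)dy .
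\]
By \eqref{strat}, the limit is $L_\vp/6$. In particular, $L_\vp\in\mathcal V$. By Lemma \ref{L:cocycle}(iii), $\|\gamma(\D_{-\kk})\|\to0$. So \eqref{equi} allows us to remove $U_{\D_{-\kk}}$ from $\Upsilon_\kk$, which proves (i).

\emph{Step 3: proof of} (ii). Take $\chi=\rho_\Lambda-\rho_{2\Lambda}$. Lemma \ref{L:trans fer} is applied after an integration by parts: if $\|I(x)\|_2\les K|x|^{1/2}$, then
\begin{equation}\label{half}
\Big\|\int\chi(X)\,dI\Big\|\les K\Lambda^{-\frac12}.
\end{equation}
This covers the four It\^o integrals in \eqref{RR} and \eqref{strat}, with $K=\|w\|_2\les p_3^2$.

It also covers $dI=F\,dx$ whenever $F$ satisfies \eqref{mix}. Indeed, $\int\chi(X)a\,dx=\int\chi=0$, so we may replace $F$ by the centered field $F-k_0^{-1}(\E F)a$; here we also use $\Var X(x)\le4|x|$. Lastly, \eqref{campbell} gives
\[
\|Q_\pm\|\les p_3^2\|\chi'\|_{L^1}\les p_3^2\Lambda^{-1}.
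\]
Together with \eqref{exact} and Lemma \ref{L:mix}, this proves the first bound.

For the second, Fubini's theorem gives
\[
\int\chi(c)\,U_{\vt_c}\sigma(S)\,dc=-\int\!\!\int_{X(x)}^{X^S(x)}\chi(c)\,dc\,dx .
\]
For $S=\D_{\pm\kk}$, the right-hand side is $\int\chi(X)\log(1\pm a/R_\pm)\,dx$, up to an error of norm $O(\kk^{-2}\Lambda^{-1})$. By \eqref{half} and Lemma \ref{L:mix}, its norm is $O(\kk^{-1}\Lambda^{-1/2})$. The translation in \eqref{T} adds a constant to $\sigma$, which $N_\Lambda-N_{2\Lambda}$ annihilates.
\end{proof}

\subsection{Superposition over the spectral parameter}
The bound on $\sigma(T_\kk)$ in Proposition \ref{P:step} loses a factor $\kk^2$. We now remove this loss.

\begin{proposition}\label{P:IR}
Let $p_2\ge p_1+8$. For all sufficiently large $\kk$ and $\Lambda$, and all $n\in\mathbb Z$,
\[
\|(N_\Lambda-\E_\Q)\,\sigma(T_\kk^n)\|\les(1+|n|\eps_\kk)\,\Lambda^{-\frac1{20}} .
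\]
\end{proposition}

\begin{proof}
By the ergodic theorem and dyadic summation, it suffices to prove the bound with $N_\Lambda-N_{2\Lambda}$ in place of $N_\Lambda-\E_\Q$. By Lemma \ref{L:cocycle}, the bounds of Proposition \ref{P:step}(ii) hold for $T_\kk^n$ with an extra factor $|n|$. Let $P=\Lambda^{1/5}$. If $P\ge\kk/4$, the bound on $\sigma$ gives $|n|\eps_\kk\Lambda^{-1/10}$, which is enough. So we assume $P<\kk/4$.

Let $(\nu_p)$ be finitely many weights, with $p>p_2$, $\sum\nu_p=0$ and $\sum p\nu_p=1$. Then
\[
\sum\nu_p(H_p-H_{p_2})(x)=x+\beta(x),\qquad\beta:=\sum\nu_ph_p .
\]
The quantity
\[
\zeta(S)=\sum\nu_p\gamma_p(S)-\sigma(S)
\]
satisfies \eqref{swap}, and $\zeta(\vt_c)=\beta(X^{-1}(c))$. Hence, for every $S$ and $\Lambda$,
\begin{equation}\label{static}
\|(N_\Lambda-1)\zeta(S)\|\le2\Big\|\int\rho_\Lambda(X)\,\beta\,a\,dx\Big\| .
\end{equation}

We choose $m=\lceil P\Lambda^{1/2}\rceil$ and the $2m$ points $p=P+jP/(2m)$, $0\le j<2m$. We put $\nu_p=-2/(mP)$ for $j<m$, and $\nu_p=2/(mP)$ for $j\ge m$. The spacing of the points is comparable to $\Lambda^{-1/2}$. By Lemma \ref{L:gap}(ii),
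\[
\E\beta(x)^2\les\frac1{mP^2}\Big(|x|+\sum_{j=1}^{2m}\big(\Lambda j^{-2}+\Lambda^{\frac12}j^{-1}\big)\Big)\les\frac{|x|+\Lambda}{P^3\Lambda^{1/2}} .
\]
By Lemma \ref{L:transfer}, and \eqref{static} at the scales $\Lambda$ and $2\Lambda$,
\[
\|(N_\Lambda-N_{2\Lambda})\zeta(T_\kk^n)\|\les\Lambda^{\frac14}P^{-\frac32}=\Lambda^{-\frac1{20}} .
\]
Since $\sum|\nu_p|=4/P$, Proposition \ref{P:step}(ii) gives
\[
\sum|\nu_p|\,\|(N_\Lambda-N_{2\Lambda})\gamma_p(T_\kk^n)\|\les|n|\eps_\kk P^2\Lambda^{-\frac12}=|n|\eps_\kk\Lambda^{-\frac1{10}} .
\]
Adding the last two estimates completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
We first compare two discretizations, in the manner of the method of commuting flows.

\begin{proposition}\label{P:cauchy}
Let $\kk_j,\kk_j'\to\infty$. Let $n_j,n_j'\in\mathbb Z$ satisfy $n_j\eps_{\kk_j}\to t$ and $n_j'\eps_{\kk'_j}\to t$. Set $S_j=T_{\kk_j}^{n_j}T_{\kk_j'}^{-n_j'}$. Then $S_j\to\Id$ in probability. Moreover, for every triple, $\|\gamma(S_j)\|\to0$ and $\|X^{S_j}-X\|_1\to0$.
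\end{proposition}

\begin{proof}
\emph{Step 1: convergence of $\gamma$.} By Lemma \ref{L:cocycle}(i) and Proposition \ref{P:step}(i), for $n\ge0$,
\begin{equation}\label{sum}
M_\vp\gamma(T_\kk^n)=\eps_\kk\sum_{i=0}^{n-1}U_{T_\kk}^iL_\vp+n\eps_\kk\,o_\kk(1).
\end{equation}
The analogous formula holds for $n<0$. With \eqref{approx}, this shows that $\|\gamma(T_\kk^n)\|\to0$ whenever $\kk\to\infty$ and $n\eps_\kk\to0$. That settles the case $t=0$. By \eqref{equi}, it also shows that
\[
\omega(s):=\limsup_{\kk\to\infty}\ \sup_{|i|\eps_\kk\le s}\|(U^i_{T_\kk}-1)L_\vp\|\longrightarrow0\quad\text{as }s\to0 .
\]

Let $t\ne0$, fix an integer $l\ge1$, and set $m_j=\lfloor n_j/l\rfloor$. By \eqref{sum},
\[
\limsup_j\big\|M_\vp\gamma(T_{\kk_j}^{m_j})-\tfrac tlL_\vp\big\|\le\tfrac{|t|}l\,\omega\big(\tfrac{2|t|}l\big).
\]
The same holds for the primed sequence. The function $S\mapsto\|M_\vp\gamma(S)\|$ is subadditive, and $S_j$ differs from $(T_{\kk_j}^{m_j}T_{\kk'_j}^{-m'_j})^l$ by fewer than $2l$ steps. Hence
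\[
\limsup_j\|M_\vp\gamma(S_j)\|\le2|t|\,\omega(2|t|/l).
\]
Letting $l\to\infty$ and using \eqref{approx}, we get $\|\gamma(S_j)\|\to0$.

\emph{Step 2: convergence of $\sigma$.} Suppose that $p_2\ge p_1+8$. We write
\[
\sigma(S_j)=(1-N_\Lambda)\sigma(S_j)+(N_\Lambda-\E_\Q)\sigma(S_j)+\E_\Q\sigma(S_j).
\]
The last term tends to zero, by \eqref{mean} and Lemma \ref{L:cocycle}(iii). The middle term is $O(\Lambda^{-1/20})$, uniformly in large $j$, by Proposition \ref{P:IR}.

For the first term, we use \eqref{static} with the two weights $\nu_{2P}=-\nu_P=1/P$. Then $\|\beta(x)\|_2\le2|x|^{1/2}/P$, and so
\[
\|(1-N_\Lambda)\sigma(S_j)\|\les P^{-1}\big(\Lambda^{\frac12}+\|\gamma_P(S_j)\|+\|\gamma_{2P}(S_j)\|\big).
\]
We let $j$, $P$ and $\Lambda$ tend to infinity, in this order. This gives $\|\sigma(S_j)\|\to0$, that is, $\|X^{S_j}-X\|_1\to0$. Taking differences removes the restriction $p_2\ge p_1+8$.

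\emph{Step 3: convergence of $u$.} By Step 2 and stationarity, $(H_p-H_0)[S_ju]\to(H_p-H_0)[u]$ in $L^1(d\mu)$ at each point. By Lemma \ref{L:gap}(ii),
\[
h_0(x,y)=\lim_{n\to\infty}\frac1n\sum_{p=1}^n(h_0-h_p)(x,y)\quad\text{in }L^2(d\mu).
\]
So the fields $H_p-H_0$ determine $\dx H_0$, which determines $u$ by \eqref{burgers}. They therefore generate the $\sigma$-algebra, and $S_j\to\Id$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
(i) By Lemma \ref{L:rev} and Proposition \ref{P:darboux}, the $T_\kk$ are commuting automorphisms. By Proposition \ref{P:cauchy}, $T_\kk^n$ converges in probability to an automorphism $\Phi_t$ whenever $\kk\to\infty$ and $n\eps_\kk\to t$. This mode of convergence implies the group law, continuity in $t$, and local uniformity in $t$. White noise has all moments in $H^s_{\rm loc}$ for $s<-1$, so the convergence holds in the stated spaces. As a limit of the $T_\kk^n$, each $\Phi_t$ commutes with translations and with every $\D_p$.

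(ii) Proposition \ref{P:cauchy} also shows that $\Delta_p^{T^n_\kk}-\Delta_{p'}^{T^n_\kk}$ converges in $L^1(d\mu)$. The limits define a lift of $\Phi_t$. This lift is continuous in $t$ in $L^1(d\mu)$, so it has a jointly measurable version. By \eqref{mean}, its means are those in Definition \ref{D:flow}(a).

By Proposition \ref{P:cauchy} and \eqref{swap}, $\gamma(T_\kk^n)$ converges in $L^1(d\Q)$. The functions $X^{T_\kk^n}$ and $Y^{T_\kk^n}$ are increasing in $x$, and they converge in probability at each point to continuous, strictly increasing functions. So the limit of $\gamma(T_\kk^n)$ is $\gamma(\Phi_t)$. By \eqref{equi}, $U^i_{T_\kk}L_\vp\to U_{\Phi_s}L_\vp$ whenever $i\eps_\kk\to s$. Dominated convergence in \eqref{sum} now gives
\begin{equation}\label{final}
M_\vp\gamma(\Phi_t)=\int_0^tU_{\Phi_s}L_\vp\,ds .
\end{equation}
The expression \eqref{L} is unchanged when all its fields are translated in $x$. So $U_{\Phi_s}L_\vp$ is its value at time $s$. By \eqref{Mgamma}, \eqref{final} is \eqref{weak}.

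(iii) Let $(\Psi_t)$ be another KP-II flow on white noise that commutes with every $\D_p$. Then it commutes with $\Phi_t$. With the lifts given by Definition \ref{D:flow}(a), it satisfies \eqref{final}. The first identity in \eqref{swap} holds pointwise, so \eqref{approx} applies to $\Psi_s$. Hence $\gamma(\Psi_s)$ is integrable and tends to zero as $s\to0$.

By \eqref{equi} and \eqref{final}, both $M_\vp\gamma(\Psi_s)$ and $M_\vp\gamma(\Phi_s)$ equal $sL_\vp+o(s)$. Let $S=\Phi_t\Psi_{-t}$. By subadditivity, $\|M_\vp\gamma(S)\|\le l\cdot o(1/l)$ as $l\to\infty$. So $\gamma(S)=0$ for every triple.

Now \eqref{static}, with $\nu_{2P}=-\nu_P=1/P$ and $P\to\infty$, gives $N_\Lambda\sigma(S)=\sigma(S)$ for every $\Lambda\geq1$. By ergodicity, $\sigma(S)=\E_\Q\sigma(S)$, and this vanishes by Definition \ref{D:flow}(a). Thus $X^S=X$ for all $p_1<p_2$. Step 3 in the proof of Proposition \ref{P:cauchy} then gives $S=\Id$.
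\end{proof}

\begin{thebibliography}{99}
\bibitem{AJRS} T. Alberts, C. Janjigian, F. Rassoul-Agha, T. Sepp\"al\"ainen, \emph{The Green's function of the parabolic Anderson model and the continuum directed polymer}, arXiv:2208.11255.
\bibitem{BC} L. Bertini, N. Cancrini, \emph{The stochastic heat equation: Feynman--Kac formula and intermittence}, J. Stat. Phys. 78 (1995).
\bibitem{BG} L. Bertini, G. Giacomin, \emph{Stochastic Burgers and KPZ equations from particle systems}, Comm. Math. Phys. 183 (1997).
\bibitem{Bo93} J. Bourgain, \emph{On the Cauchy problem for the Kadomtsev--Petviashvili equation}, Geom. Funct. Anal. 3 (1993).
\bibitem{Bo94} J. Bourgain, \emph{Periodic nonlinear Schr\"odinger equation and invariant measures}, Comm. Math. Phys. 166 (1994).
\bibitem{CF} A. Chapouto, J. Forlano, \emph{A continuum of invariant measures for the periodic KdV and mKdV equations}, arXiv preprint (2023).
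\bibitem{Chen} X. Chen, \emph{Scattering for the KP-II equation}, arXiv:2610.13753.
\bibitem{NLS} \emph{Cubic NLS on the circle with white-noise initial data: a strong solution}, arXiv:2612.12903.
\bibitem{Duf} D. Dufresne, \emph{The distribution of a perpetuity, with applications to risk theory and pension funding}, Scand. Actuar. J. (1990).
\bibitem{DR} A. Dunlap, L. Ryzhik, \emph{Viscous shock solutions to the stochastic Burgers equation}, Arch. Ration. Mech. Anal. 242 (2021).
\bibitem{Fl} F. Flandoli, \emph{Weak vorticity formulation of 2D Euler equations with white noise initial condition}, Comm. Partial Differential Equations 43 (2018).
\bibitem{GoJ} P. Gon\c{c}alves, M. Jara, \emph{Nonlinear fluctuations of weakly asymmetric interacting particle systems}, Arch. Ration. Mech. Anal. 212 (2014).
\bibitem{GRSS} S. Groathouse, F. Rassoul-Agha, T. Sepp\"al\"ainen, E. Sorensen, \emph{Jointly invariant measures for the Kardar--Parisi--Zhang equation}, Ann. Probab. 53 (2025).
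\bibitem{GuJ} M. Gubinelli, M. Jara, \emph{Regularization by noise and stochastic Burgers equations}, Stoch. Partial Differ. Equ. Anal. Comput. 1 (2013).
\bibitem{GP} M. Gubinelli, N. Perkowski, \emph{Energy solutions of KPZ are unique}, J. Amer. Math. Soc. 31 (2018).
\bibitem{HHK} M. Hadac, S. Herr, H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e C 26 (2009).
\bibitem{HGKV} B. Harrop-Griffiths, R. Killip, M. Vi\c{s}an, \emph{Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$}, Forum Math. Pi 12 (2024).
\bibitem{HST} S. Herr, R. Schippa, N. Tzvetkov, \emph{The Cauchy problem for the periodic Kadomtsev--Petviashvili--II equation below $L^2$}, arXiv:2407.12222.
\bibitem{JRS} C. Janjigian, F. Rassoul-Agha, T. Sepp\"al\"ainen, \emph{Ergodicity and synchronization of the Kardar--Parisi--Zhang equation}, arXiv:2211.06779.
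\bibitem{KMV} R. Killip, J. Murphy, M. Vi\c{s}an, \emph{Invariance of white noise for KdV on the line}, Invent. Math. 222 (2020).
\bibitem{KV} R. Killip, M. Vi\c{s}an, \emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. 190 (2019).
\bibitem{KVZ} R. Killip, M. Vi\c{s}an, X. Zhang, \emph{Low regularity conservation laws for integrable PDE}, Geom. Funct. Anal. 28 (2018).
\bibitem{LRS} J. Lebowitz, H. Rose, E. Speer, \emph{Statistical mechanics of the nonlinear Schr\"odinger equation}, J. Stat. Phys. 50 (1988).
\bibitem{MS} V. Matveev, M. Salle, \emph{Darboux transformations and solitons}, Springer, 1991.
\bibitem{Miwa} T. Miwa, \emph{On Hirota's difference equations}, Proc. Japan Acad. Ser. A 58 (1982).
\bibitem{MST} L. Molinet, J.-C. Saut, N. Tzvetkov, \emph{Global well-posedness for the KP-II equation on the background of a non localized solution}, arXiv:1010.3996.
\bibitem{OW} N. O'Connell, J. Warren, \emph{A multi-layer extension of the stochastic heat equation}, Comm. Math. Phys. 341 (2016).
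\bibitem{OY} N. O'Connell, M. Yor, \emph{Brownian analogues of Burke's theorem}, Stochastic Process. Appl. 96 (2001).
\bibitem{Oh} T. Oh, \emph{Invariance of the white noise for KdV}, Comm. Math. Phys. 292 (2009).
\bibitem{OTW} T. Oh, N. Tzvetkov, Y. Wang, \emph{Solving the 4NLS with white noise initial data}, Forum Math. Sigma 8 (2020).
\bibitem{Pom} L. Pompili, \emph{On the B\"acklund transform and the stability of the line soliton of the KP-II equation on $\R^2$}, arXiv:2412.12530.
\bibitem{QR} J. Quastel, D. Remenik, \emph{KP governs random growth off a 1-dimensional substrate}, Forum Math. Pi 10 (2022).
\bibitem{QV} J. Quastel, B. Valk\'o, \emph{KdV preserves white noise}, Comm. Math. Phys. 277 (2008).
\end{thebibliography}

\end{document}
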